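\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Syn}{\mathrm{Syn}}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}

\title[On the nonexistence of $V(n)$]{On the nonexistence of the Smith-Toda
complex $V(n)$ for $n \ge 2\sqrt{p-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

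\begin{abstract}
We prove that the Smith-Toda complex $V(n)$ does not exist at the prime $p$
if $n \ge 2\sqrt{p-1}$. The best previous bound, due to Nave, was
$n \ge (p+1)/2$. The proof uses a general obstruction to realizing
$BP_*BP$-comodules that are killed by $p$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

Let $p$ be a prime, and let $I_{n+1}$ denote the ideal $(p,v_1,\ldots,v_n)$
of $BP_*$. A Smith-Toda complex $V(n)$ is a finite $p$-local spectrum whose
$BP$-homology is the comodule $BP_*/I_{n+1}$. One tries to construct these
complexes by killing $p, v_1, v_2, \ldots$ in turn. The periodicity theorem
\cite{HopkinsSmith} only allows one to kill some power of each generator. At
the prime $3$, for instance, the minimal self-map of $V(1)$ is the map
$v_2^9$ of Behrens and Pemmaraju \cite{BP}, and there is no $V(2)$. The
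question of how long first powers can be used goes back to Smith
\cite{Smith} and Toda \cite{Toda}. Our main theorem says that at most about
$2\sqrt{p}$ steps are possible.

\begin{thm}\label{mainthm}
Let $p \ge 17$ and $n \ge 2\sqrt{p-1}$. Then $V(n)$ does not exist at the
prime $p$. More generally, if $\mathfrak{a}$ is a proper invariant ideal
containing $I_{n+1}$, then the comodule $BP_*/\mathfrak{a}$ is not the
$BP$-homology of a spectrum.
\end{thm}

For $n \le 4$ it is known that $V(n)$ exists exactly when $p > 2n$. Existence
for $n = 1,2,3$ is due to Adams \cite{Adams}, Smith \cite{Smith}, and Toda
\cite{Toda}. A $V(4)$ was recently constructed at $p = 1009$ by OpenAI
\cite{OpenAI4}, and at all $p \ge 11$ by Angeltveit \cite{Angeltveit4}. It is
proved in \cite{OpenAIn} that every $V(n)$ exists at some prime, with no
explicit bound on that prime. In the other direction, there is no $V(1)$ at
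$p=2$, no $V(2)$ at $p=3$ \cite{Toda}, and no $V(3)$ at $p=5$
\cite[ch.~7]{Ravenel}. Nave \cite{Nave} proved that $V((p+1)/2)$ does not
exist for $p \ge 7$, using the homotopy fixed points of a finite group acting
on Morava $E$-theory of height $p-1$. Theorem~\ref{mainthm} improves on this
at every prime $p \ge 17$. The table gives the least $n$ excluded by each
result.

\medskip
\begin{center}
\begin{tabular}{c|cccccc}
\hline
$p$ & 17 & 19 & 23 & 29 & 101 & 1009 \\
\hline \hline
Nave & 9 & 10 & 12 & 15 & 51 & 505 \\
Theorem~\ref{mainthm} & 8 & 9 & 10 & 11 & 20 & 64 \\
\hline
\end{tabular}
\end{center}
\medskip

Our strategy is to exploit the fact that $BP_*/p$ is an associative algebra,
while the mod $p$ Moore spectrum is not coherently associative. A
$BP_*BP$-comodule $M$ that is killed by $p$ carries a natural operator
$$ \sigma_M \in \ext^{2,0}_{BP_*BP/p}(M,M), $$
the $k$-invariant of the derived tensor product $\FF_p \otimes_{\ZZ} M$. We
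describe it in Section~\ref{sec:sigma}. In Section~\ref{sec:obstruction} we
prove the following necessary condition for $M$ to be realizable.

\begin{thm}\label{thm:obstruction}
Let $p$ be odd and let $q = 2p-2$. Suppose that $X$ is a spectrum, and that
$M = BP_*X$ is killed by $p$ and concentrated in degrees divisible by $q$.
Then
$$ \alpha_1 \cdot \sigma_M^{p-1} = 0 \quad \text{in } 
\ext^{2p-1,q}_{BP_*BP/p}(M,M). $$
\end{thm}

The rest of the paper shows that this class is non-zero for
$M = BP_*/I_{n+1}$. The cells of $M$ over $BP_*/p$ are indexed by the subsets
of $\{1,\ldots,n\}$. Roughly speaking, $\sigma$ acts as a derivation which
either lowers one index of a subset or deletes it. The subsets with $r$
elements correspond to Young diagrams in an $r \times (n-r)$ rectangle, and
lowering an index by one removes a box. There is room for $p-1$ boxes as soon
as $n^2/4 \ge p-1$, and this is the source of the square root. The
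coefficient that has to be non-zero is a number of standard Young tableaux
with $p-1$ boxes, and it is prime to $p$.

In Section~\ref{sec:May} we use the May spectral sequence to show that
certain products in the cohomology of the algebra of reduced powers are
non-zero. In Section~\ref{sec:linear} we compute $\sigma$ on the cells
indexed by subsets with one element. In Section~\ref{sec:mainthmpf} a product
rule carries this calculation to the other cells, and completes the proof of
Theorem~\ref{mainthm}.

One consequence is that the pattern seen for $n \le 4$ does not continue.

\begin{cor}\label{cor:primes}
If $V(n)$ exists at a prime $p$, then $p > n^2/4+1$. For every $n \ge 8$
there is a prime $p > 2n$ at which $V(n)$ does not exist.
\end{cor}

\begin{proof}
For $p \ge 17$ the first statement is Theorem~\ref{mainthm}. For $p \le 13$
it follows from the earlier results quoted above, because a suitable skeleton
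of a $V(n)$ is a $V(n-1)$. For the second statement we need a prime with
$2n < p \le n^2/4+1$. For $n = 8,\ldots,15$ take
$p = 17,19,23,23,29,29,29,31$. For $n \ge 16$ use Bertrand's postulate.
\end{proof}

We do not determine the largest $n$ for which $V(n)$ exists at a given prime,
and we prove no existence results. In particular, we do not know whether
$\sqrt{p}$ is the true order of magnitude.

Several ingredients come from earlier work. The operator $\sigma$ is the
cohomology operator of a hypersurface, as in Eisenbud \cite{Eisenbud}. The
failure of the Moore spectrum to be $A_p$ is classical; see
\cite{AngeltveitTHH}. We measure it with B\"okstedt's theorem
\cite{Bokstedt}, in the spirit of the comparison of algebraic and topological
$k$-invariants by Dugger and Shipley \cite{DuggerShipley}. The setting of
Section~\ref{sec:obstruction} is Pstr\k{a}gowski's category of synthetic
spectra \cite{Pstragowski}, and the functor $T$ used there is taken from the
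obstruction theory of Pstr\k{a}gowski and VanKoughnett \cite{PV}. Indexing
May generators by intervals and counting base $p$ carries are also features
of the calculations for $V(4)$ in \cite{OpenAI4} and \cite{Angeltveit4}.

\begin{conventions}
From now on $p$ is odd, $q = 2p-2$, and spectra are $p$-local. We write
$$ A = BP_*, \qquad F = A/p, \qquad I = (p,v_1,v_2,\ldots), \qquad
k = A/I = \FF_p, $$
and $P_* = BP_*BP/I = \FF_p[t_1,t_2,\ldots]$. The cohomology of this Hopf
algebra is $H^{s,t}(P_*)$. The cocycle $[t_1]$ represents
$\alpha_1 \in \ext^{1,q}_{BP_*BP}(A,A)$, and its image in $H^*(P_*)$ is
$h_0$.

Comodules are concentrated in internal degrees divisible by $q$, so the
internal grading causes no signs. We write $\Sigma$ for the homological
suspension and $M(t)$ for the internal shift, so that
$\ext^{s,t}(M,N) = [M, \Sigma^s N(t)]$. Tensor products are derived. An
algebra is an $E_1$-algebra, and a commutative algebra is an
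$E_\infty$-algebra. The symbol $\doteq$ means equality up to a non-zero
scalar.
\end{conventions}

\section{The operator $\sigma$ and its product rule}\label{sec:sigma}

In this section we define $\sigma$ and prove the three facts about it that we
need.

Let $\cD$ be the localizing subcategory generated by the objects $A(jq)$,
$j \in \ZZ$, in Hovey's stable $\infty$-category of $BP_*BP$-comodules
\cite{Hovey}, \cite[\S 3]{Pstragowski}. By the Landweber filtration theorem,
this is the direct factor consisting of the objects concentrated in internal
degrees divisible by $q$. It is presentably symmetric monoidal, and we write
$\otimes_A$ for its tensor product. It has a $t$-structure, compatible with
$\otimes_A$, whose heart is the category of comodules and whose bounded
objects form the usual bounded derived category. We denote the homology
comodules of an object by $H_j$. The categories of $F$-modules and of
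$k$-modules in $\cD$ are related in the same way to comodules over
$BP_*BP/p$ and over $P_*$.

The bimodule $F \otimes_A F$ has $H_0 = H_1 = F$ and no other homology. Since
$A \to F$ is onto, an object of the heart has at most one $F$-bimodule
structure. We therefore have a cofiber sequence of $F$-bimodules
\begin{equation}\label{eq:sigma}
\Sigma F \to F \otimes_A F \to F \xrightarrow{\sigma} \Sigma^2 F.
\end{equation}
Tensoring it over $F$ with an $F$-module $M$ gives a natural cofiber sequence
of $F$-modules
\begin{equation}\label{eq:sigmaM}
\Sigma M \to F \otimes_A M \to M \xrightarrow{\sigma_M} \Sigma^2 M.
\end{equation}
Here $F$ acts on $F \otimes_A M$ through the left factor. For $M = F$ the
sequence splits, so $\sigma_F = 0$.

\begin{lem}\label{lem:HH}
Every map of $F$-bimodules $F \to \Sigma^{2p-1}F(q)$ is a scalar multiple of
$\alpha_1 \sigma^{p-1}$.
\end{lem}

\begin{proof}
Let $HH^s$ be the group of bimodule maps $F \to \Sigma^s F(q)$. It vanishes
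for $s<0$, and (\ref{eq:sigma}) gives exact sequences
$$ HH^{s-2} \xrightarrow{\sigma} HH^s \to \ext^{s,q}_{BP_*BP}(A,F). $$
The cobar complex shows that the last group is zero for $s \ge 2$, and that
for $s=1$ it is $\FF_p$, generated by the image of $\alpha_1$. Thus $HH^1$ is
generated by $\alpha_1$, and $HH^{2p-1} = \sigma^{p-1} HH^1$.
\end{proof}

\begin{lem}[{\bf Product Rule}]\label{lem:product}
Let $V$ be the quotient of $F$ by an invariant ideal, with multiplication
$\mu: V \otimes_F V \to V$. Then
$$ \sigma_V \circ \mu = \mu \circ (\sigma_V \otimes 1 + 1 \otimes \sigma_V). $$
\end{lem}

\begin{proof}
The commutative $F$-algebra $F \otimes_A V$ has $H_0 = H_1 = V$ and no other
homology, and $\sigma_V$ is its $k$-invariant. The maps in the Postnikov
tower of a connective algebra are square-zero extensions
\cite[7.4.1.28]{HA}. Hence $\sigma_V$ is a derivation.
\end{proof}

\begin{lem}\label{lem:twocell}
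Let $F'$ and $F''$ be internal shifts of $F$, and let
$0 \to F' \to N \to F'' \to 0$ be an extension of $BP_*BP/p$-comodules with
class $x \in \ext^{1,*}_{BP_*BP}(A,F)$. Let
$\delta x \in \ext^{2,*}_{BP_*BP}(A,F)$ be the mod $p$ Bockstein of $x$. Then
$\sigma_N$ is the composite
$$ N \to F'' \xrightarrow{\pm \delta x} \Sigma^2 F' \to \Sigma^2 N. $$
\end{lem}

\begin{proof}
Let $A''$ be the shift of $A$ with $A''/p = F''$. Let
$0 \to F' \to C \to A'' \to 0$ be the extension with class $x$, so that
$N = C/p$. Then $F \otimes_A C$ is the fiber of
$$ (x, \pm\delta x): F'' \to \Sigma F \otimes_A F' \simeq
\Sigma F' \oplus \Sigma^2 F'. $$
Since $N$ is the fiber of the first component, $F \otimes_A C$ is the fiber
of the composite $N \to F'' \xrightarrow{\pm\delta x} \Sigma^2 F'$. The map
$F \otimes_A C \to F \otimes_A N$ is the identity on $H_0$ and the inclusion
$F' \to N$ on $H_1$. The lemma follows by comparing $k$-invariants.
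\end{proof}

\section{The obstruction to realizing a comodule killed by $p$}
\label{sec:obstruction}

In this section we prove Theorem~\ref{thm:obstruction}. We will construct a
bimodule map $\omega$ as in Lemma~\ref{lem:HH}, show that it is non-zero, and
show that it acts trivially on every realizable comodule.

We use the following facts about the category $\Syn$ of $BP$-synthetic
spectra \cite[\S 4]{Pstragowski}; they are summarized in \cite[\S 9]{BHS}.
\begin{itemize}
\item $\Syn$ is a presentably symmetric monoidal stable $\infty$-category.
There is a fully faithful additive functor $\nu$ from spectra to $\Syn$. It
preserves those cofiber sequences that are short exact in $BP$-homology.
\item The unit is $\one = \nu S^0$. The objects $\nu S^j$ are compact, and
$\nu S^i \otimes \nu S^j \simeq \nu S^{i+j}$.
\item There is a map $\tau: \Sigma \nu S^{-1} \to \one$ whose cofiber $C\tau$
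is a commutative algebra. There is a fully faithful, colimit preserving,
monoidal functor from $C\tau$-modules to the stable category of
$BP_*BP$-comodules. It carries $C\tau \otimes \nu X$ to $BP_*X$, naturally in
$X$.
\end{itemize}
We need the version of this category that takes sparseness into account.

\begin{prop}\label{prop:sparse}
Let $\cS \subset \Syn$ be the localizing subcategory generated by the objects
$\nu S^{jq}$, $j \in \ZZ$. Then $C\tau^q$ is a commutative algebra in $\cS$,
and its category of modules in $\cS$ is monoidally equivalent to $\cD$. Under
this equivalence $C\tau^q \otimes \nu S^{-jq}$ corresponds to $A(jq)$. If
$BP_*X$ is concentrated in degrees divisible by $q$, then it corresponds to
$C\tau^q \otimes \widetilde{X}$ for some $\widetilde{X} \in \cS$.
\end{prop}

\begin{proof}
The subcategory $\cS$ is closed under tensor products, and it contains
$C\tau^q$. Its inclusion has a lax symmetric monoidal right adjoint $\rho$,
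which commutes with tensoring by the dualizable object $C\tau^q$.

Let $X$ be as in the statement. The fiber of
$C\tau^q \otimes \nu X \to C\tau \otimes \nu X$ is built from suspensions of
the objects $\nu S^{-i} \otimes C\tau \otimes \nu X$ with $0<i<q$. These are
killed by $\rho$, because $\ext^{*,t}_{BP_*BP}(A,BP_*X)$ vanishes unless $q$
divides $t$. Hence
\begin{equation}\label{eq:rho}
C\tau^q \otimes \rho\nu X \simeq \rho(C\tau \otimes \nu X).
\end{equation}
For $X = S^0$ this identifies $C\tau^q$ with the commutative algebra
$\rho C\tau$. Extension of scalars along $\rho C\tau \to C\tau$ is symmetric
monoidal and preserves colimits. It carries the compact generators
$\rho C\tau \otimes \nu S^{-jq}$ to the compact objects $A(jq)$, and by
adjunction it induces equivalences on their mapping spectra. It is therefore
an equivalence onto $\cD$, with inverse $\rho$. By (\ref{eq:rho}) we may take
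$\widetilde{X} = \rho \nu X$.
\end{proof}

We will now write $A$ for the algebra $C\tau^q$ as well, and identify $\cD$
with the category of $A$-modules in $\cS$. In this section an undecorated
$\otimes$ is the tensor product of $\cS$. Put
$$ \overline{A} = \fib(\one \to A) \simeq \Sigma^q \nu S^{-q}, $$
so that $A \otimes \overline{A} \simeq \Sigma^q A(q)$. Applying $\nu$ to the
cofiber sequence $S^{-q} \to S^{-q} \cup_{\alpha_1} e^0 \to S^0$ gives a
boundary map
\begin{equation}\label{eq:alpha}
\widetilde{\alpha}: \Sigma^{q-1}\one \to \overline{A}
\qquad \text{with} \qquad A \otimes \widetilde{\alpha} \doteq \alpha_1.
\end{equation}

For $M \in \cD$, let $TM = A \otimes M$, regarded as an object of $\cD$
through the \emph{left} factor. The functor $T$ is lax monoidal, and the
action map $TM \to M$ is a monoidal natural transformation.

\begin{lem}\label{lem:T}
The fiber $K_M$ of $TM \to M$ is equivalent to $\Sigma^{q+1}M(q)$. If $M$ is
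the $BP$-homology of a spectrum, then $TM \to M$ has a section in $\cD$.
\end{lem}

\begin{proof}
The left unit splits $TA \to A$, so
$K_A \simeq A \otimes \Sigma\overline{A} \simeq \Sigma^{q+1}A(q)$. Thus $TA$
is a connective commutative algebra in $\cD$ with $H_0 = A$. The $TA$-module
$K_A$ has homology in a single degree, so its module structure is restricted
along $TA \to A$. In particular, the left and right actions of $A$ on $K_A$
agree, and $K_M \simeq K_A \otimes_A M \simeq \Sigma^{q+1}M(q)$.

If $M$ is realizable, then $M \simeq A \otimes \widetilde{X}$ by
Proposition~\ref{prop:sparse}. Applying $A \otimes -$ to the map
$\widetilde{X} \to M$ gives the section.
\end{proof}

Let $E = TF$. This is an algebra in $\cD$ with $H_0 = F$ and
$H_{q+1} = F(q)$, and with no other homology. Besides the truncation
$E \to F$, there is the inclusion of the right factor
$$ \eta: F \to A \otimes F = E. $$
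This is a section of the truncation as a map of algebras in $\cS$, but it
need not be $A$-linear. Define an $F$-bimodule
$$ L = \fib(F \otimes_E F \to F). $$

Let $M$ be a comodule killed by $p$. Then $K_M \to TM \to M$ is a fiber
sequence of $E$-modules. Since $K_M$ has homology in a single degree, it is
an $F$-module. The boundary map $M \to \Sigma K_M$ thus extends to an
$F$-linear map
$$ \psi: F \otimes_E M \to \Sigma K_M. $$

\begin{lem}\label{lem:L}
The object $L \otimes_F M$ is $(q+2)$-connective, and the composite
$$ L \otimes_F M \to F \otimes_E M \xrightarrow{\psi} \Sigma K_M $$
is an isomorphism on $H_{q+2}$.
\end{lem}

\begin{proof}
The $E$-module $TM$ is obtained from $M$ by extension of scalars along
$\eta$. So $F \otimes_E TM \simeq M$, and the first map in the cofiber
sequence
$$ F \otimes_E TM \to F \otimes_E M \to \Sigma F \otimes_E K_M $$
is a section of the action map $F \otimes_E M \to M$. The fiber of that
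action map is $L \otimes_F M$, which therefore maps by an equivalence to
$\Sigma F \otimes_E K_M$. Finally, $F \otimes_E K_M$ is $(q+1)$-connective,
and the action map $F \otimes_E K_M \to K_M$ is an isomorphism on $H_{q+1}$.
\end{proof}

Taking $M = F$, we see that the lowest homology of $L$ is $H_{q+2}L = F(q)$.
Define $\omega$ to be the composite of bimodule maps
$$ \omega: \Sigma F \simeq \fib(F \otimes_A F \to F) \to L \to
\tau_{\le q+2} L \simeq \Sigma^{q+2} F(q). $$

\begin{prop}\label{prop:omega}
We have $\omega \doteq \alpha_1 \sigma^{p-1}$.
\end{prop}

\begin{proof}
Since $q+1 = 2p-1$, Lemma~\ref{lem:HH} applies, and it suffices to prove that
$\omega \ne 0$. Suppose that $\omega = 0$. We will construct an impossible
ring spectrum.

By \cite[7.4.1.28]{HA}, the map $E \to F$ is a square-zero extension of
algebras in $\cD$. The cotangent complex of an associative algebra is the
fiber of its multiplication \cite[7.3.5.1]{HA}, so the extension is
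classified by a bimodule map
$$ d: \fib(F \otimes_A F \to F) \to \Sigma K_F. $$
The derivation $d$ becomes trivial on restriction to $E$. This means that it
vanishes on $\fib(F \otimes_A F \to F \otimes_E F)$, which is the base change
of the cotangent complex of $E$. Hence $d$ factors through $L$, and then
through $\tau_{\le q+2}L$. So $d$ factors through $\omega$, and $d=0$. It
follows that $E \to F$ has a section $\lambda: F \to E$ as a map of algebras
in $\cD$.

Let $\widetilde{F}$ be the pullback of $\lambda$ and $\eta$, formed in
algebras in $\cS$. Its projection to the source of $\lambda$ has fiber
$\fib(\eta) = \overline{A} \otimes F$. Since $\lambda$ is a map of
$A$-algebras, the composite $A \to F \xrightarrow{\lambda} A \otimes F$ is
the inclusion of the left factor. We obtain a map of fiber sequences
$$ \xymatrix{
\overline{A} \ar[r] \ar[d] & \one \ar[r] \ar[d] & A \ar[d] \\
\overline{A} \otimes F \ar[r] & \widetilde{F} \ar[r] & F
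} $$
in which the left vertical map is induced by the unit of $F$.

Now consider the $E_1$-ring spectrum $R = \map(\one, \widetilde{F})$. We have
\begin{align*}
\pi_i \map(\one, F) &= \ext^{-i,0}_{BP_*BP}(A,F), \\
\pi_i \map(\one, \overline{A} \otimes F) &= \ext^{q-i,q}_{BP_*BP}(A,F).
\end{align*}
So the only non-zero homotopy groups of $R$ in degrees less than $q$ are
$\pi_0 R = \FF_p$ and $\pi_{q-1}R = \FF_p$. By (\ref{eq:alpha}) and the
diagram, $\pi_{q-1}R$ is generated by the composite
$$ \Sigma^{q-1}\one \xrightarrow{\widetilde{\alpha}} \overline{A} \to \one
\to \widetilde{F}. $$
Since $\nu$ is fully faithful, the connective cover of $\map(\one,\one)$ is
the sphere spectrum. We conclude that the unit $S^0 \to R$ is non-zero on
$\pi_{q-1}$.

On the other hand, $\tau_{\le q-1}R$ is a square-zero extension of $H\FF_p$
by $\Sigma^{q-1}H\FF_p$. It is classified by an element of the topological
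Hochschild cohomology group $THH^{q+1}(\FF_p)$, which is dual to
$THH_{q+1}(\FF_p)$. By B\"okstedt's theorem \cite{Bokstedt}, $THH_*(\FF_p)$
is concentrated in even degrees. So the extension splits, and the unit of
$\tau_{\le q-1}R$ factors through $H\FF_p$. It is therefore zero on
$\pi_{q-1}$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Consider the composite of $F$-linear maps
$$ \Sigma M \to F \otimes_A M \to F \otimes_E M \xrightarrow{\psi}
\Sigma K_M. $$
The composite of the last two maps is the $F$-linear extension of the
boundary map $M \to \Sigma K_M$, regarded as a map in $\cD$. It is zero by
Lemma~\ref{lem:T}. The composite of the first two maps factors through the
map $\Sigma M \to L \otimes_F M$ induced by $\Sigma F \to L$. By
Lemma~\ref{lem:L}, the whole composite is therefore $\omega \otimes_F M$, up
to an automorphism of its target. So $\omega \otimes_F M = 0$, and the
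theorem follows from Proposition~\ref{prop:omega}.
\end{proof}

\section{Selected calculations of $H^*(P_*)$}\label{sec:May}

In this section and the next we assume that $2n<p$.

The May spectral sequence \cite[\S 3.2]{Ravenel} is a multiplicative spectral
sequence converging to $H^*(P_*)$. Its $E_1$-term is exterior on classes
$h_{i,j}$ and polynomial on classes $b_{i,j}$. We reindex these as
$$ h[i,j] = h_{j-i,\,i} \quad (0 \le i<j), \qquad
b[i,j] = b_{j-i,\,i-1} \quad (1 \le i<j). $$
They have cohomological degrees $1$ and $2$, respectively, and both have
internal degree $q(p^i + \cdots + p^{j-1})$. We call either of them an
\emph{arrow} from $i$ to $j$, of length $j-i$. The arrows starting at $0$ are
all exterior, and $h[0,j]$ has the same internal degree as $v_j$. The arrows
of length one are permanent cycles. We also write $b[i,i+1]$ for the
cohomology class usually called $b_{i-1}$. Up to sign it is the image in
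$H^2(P_*)$ of the Bockstein $\delta[t_1^{p^i}]$.

\begin{lem}\label{lem:sparse}
Suppose that $t \le \abs{v_n}$, and that $t/q \equiv -j \pmod p$ for some $j$
with $1 \le j \le n$. Then $H^{*,t}(P_*) = 0$.
\end{lem}

\begin{proof}
For a monomial of internal degree $t$, the number of arrows starting at $0$
is congruent to $t/q$ modulo $p$. This number is at most $n$, and $n<p-j$.
\end{proof}

\begin{lem}\label{lem:carry}
Let $1 \le r<n$. Let $a_0 = 1$ and $a_1, \ldots, a_r \in \{1,\ldots,n\}$, and
put
$$ t = \sum_{l=0}^r \abs{v_{a_l}}, \qquad
e = \sum_{l=0}^r a_l - \binom{r+2}{2}. $$
Let $x$ be a non-zero monomial of bidegree $(s,t)$ with $s \le 2p-r-2$. Then
$s \le r+1+2e$. If moreover $s \ge r+2e$, then $x$ is the product of
$h[0,1]\,h[0,2] \cdots h[0,r+1]$ with arrows of length one.
\end{lem}

\begin{proof}
For $i \ge 0$, let $c_i$ be the number of arrows of $x$ which cover the
interval $[i,i+1]$, minus the number of $l$ with $a_l>i$. Comparing internal
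degrees gives $\sum c_i p^i = 0$. The main point is to show that every $c_i$
is zero.

The carries $\kappa_i = (c_0 + c_1p + \cdots + c_ip^i)/p^{i+1}$ are integers,
almost all zero, and
$$ c_i = p\kappa_i - \kappa_{i-1}, \qquad \kappa_{-1} = 0. $$
Since $c_i \ge -(r+1) > -p$, induction shows that $\kappa_i \ge 0$. Since
$t<\abs{v_{n+1}}$, at most $n$ arrows start at $0$, and so $\kappa_0 = 0$.
For $i \ge 1$, let $m_i$ be the number of $l$ with $a_l = i$. Then
$$ c_i - c_{i-1} = \#\{\text{arrows starting at } i\}
- \#\{\text{arrows ending at } i\} + m_i. $$

Suppose that some carry is positive, and let $\kappa_i$ be the first one.
Then $c_i - c_{i-1} \ge p$, so at least $p-m_i$ arrows start at $i$. Let
$j-1$ be the last index at which $\kappa$ attains its maximum. Then
$$ c_{j-1} - c_j = p(\kappa_{j-1} - \kappa_j) + (\kappa_{j-1} - \kappa_{j-2})
\ge p, $$
so at least $p$ arrows end at $j$. An arrow that we have counted twice goes
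from $i$ to $j$, and all but at most one of these have cohomological degree
$2$. Therefore
$$ s \ge (p-m_i) + p - 1. $$
Since $s \le 2p-r-2$, this forces $m_i = r+1$. Then $i = a_0 = 1$ and
$t = (r+1)q < pq$. But at least $p-m_1>0$ arrows start at $1$, and each has
internal degree at least $pq$. This is a contradiction, so all $c_i$ vanish.

It follows that exactly $r+1$ arrows start at $0$, and that the lengths of
all the arrows add up to $\sum a_l$. The arrows starting at $0$ are distinct,
so their lengths add up to $\binom{r+2}{2} + d$ for some $d \ge 0$. The
remaining arrows have total length $e-d$. The cohomological degree of an
arrow is at most twice its length, and it falls short of this by at least $2$
if the length exceeds one. So $s \le r+1+2(e-d)$. If $s \ge r+2e$, then $d=0$
and the remaining arrows all have length one.
\end{proof}

Call a sequence of integers $(n_1,\ldots,n_r)$ \emph{admissible} if
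$$ r < n_1 < \cdots < n_r \le n \qquad \text{and} \qquad
\sum_{i=1}^r (n_i - i) = p-1. $$

\begin{prop}\label{prop:May}
Let $(n_1,\ldots,n_r)$ be admissible.
\begin{enumerate}
\item In internal degree $\abs{v_1} + \cdots + \abs{v_{r+1}}$, the group
$H^{r+1}(P_*)$ is spanned by a class $g$ which is detected by
$h[0,1] \cdots h[0,r+1]$.
\item The class
$$ z = g \cdot \prod_{i=1}^r \ \prod_{j=i+1}^{n_i-1} b[j,j+1]
\ \in \ H^{2p-r-1}(P_*) $$
is non-zero.
\item If $1 \le a_i \le n$ and $\sum_{i=1}^r a_i < \sum_{i=1}^r n_i$, then
$H^{2p-r-2}(P_*)$ vanishes in internal degree
$q + \sum_{i=1}^r \abs{v_{a_i}}$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply Lemma~\ref{lem:carry} with $a_l = l+1$, so that $e=0$. In
cohomological degrees $r$, $r+1$, and $r+2$, the only monomial is
$h[0,1] \cdots h[0,r+1]$.

For (2), take $a_i = n_i$, so that $e = p-r-1$. The class $z$ has internal
degree $t$ and cohomological degree $r+1+2e = 2p-r-1$. The corresponding
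monomial is a non-zero permanent cycle in the $E_1$-term. A differential
hitting it would start in cohomological degree $r+2e = 2p-r-2$. By
Lemma~\ref{lem:carry} and (1), every monomial in that bidegree is a product
of permanent cycles. So there is no such differential.

In (3) we have $e \le p-r-2$, so $r+1+2e < 2p-r-2$. By Lemma~\ref{lem:carry}
the $E_1$-term vanishes in the bidegree in question.
\end{proof}

\section{The action of $\sigma$ on the Koszul generators}\label{sec:linear}

Let $J = (v_1,\ldots,v_n) \subset F$, and let $V = F/J = BP_*/I_{n+1}$. We
will study $\sigma_V$ after extending scalars to $k$. Put
$$ W = k \otimes_F V, \qquad D = k \otimes_F \sigma_V: W \to \Sigma^2 W. $$
Then $W$ is a commutative algebra in the derived category of
$P_*$-comodules. Let $u: k \to W$ be its unit and $\epsilon: W \to k$ its
augmentation. We have $Du = 0$, because $\sigma_F = 0$. The Koszul complex
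shows that $H_jW = \Lambda^j Y$, where $Y = J/IJ$.

The $P_*$-comodule $Y$ has a basis $y_1,\ldots,y_n$ given by the classes of
$v_1,\ldots,v_n$. Let $Y_j$ be the subcomodule spanned by $y_1,\ldots,y_j$,
with $Y_j = 0$ for $j \le 0$. We call the quotient $Y_j/Y_{j-1}$ the
\emph{top cell} of $Y_j$.

Say that a $BP_*BP/p$-comodule $M$ is \emph{linear} if $\tor_j^F(k,M)$ is
finite dimensional for all $j$, vanishes for $j>n$, and is concentrated in
positive degrees congruent to $(j+1)q$ modulo $pq$. Since
$\abs{v_i} \equiv q \pmod{pq}$, the comodule $J$ is linear. So is any
comodule which is free over $F$, or over $V$, on finitely many generators
whose degrees are among the $\abs{v_i}$.

\begin{lem}\label{lem:linear}
If $M$ is linear, then for all $j \le n$ and all $m$ the map
$$ [Y_j, \Sigma^m k \otimes_F M] \to [Y_j, \Sigma^m M/IM] $$
is an isomorphism.
\end{lem}

\begin{proof}
The fiber of $k \otimes_F M \to M/IM$ is built from finitely many suspensions
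of copies of $k$, in positive internal degrees congruent to
$2q, \ldots, (n+1)q$ modulo $pq$. By Lemma~\ref{lem:sparse} there are no
non-zero maps from a composition factor of $Y_j$ to any suspension of one of
these.
\end{proof}

The boundary map $\partial: W \to \Sigma k \otimes_F J$ is the cofiber of
$u$, so we have a splitting
$$ (\epsilon, \partial): W \simeq k \oplus \Sigma k \otimes_F J. $$
By Lemma~\ref{lem:linear} there is a unique map
$$ \iota: \Sigma Y \to W $$
which is the identity on $H_1$ and satisfies $\epsilon\iota = 0$. By the same
lemma, every map from $\Sigma Y$ to a suspension of the second summand
factors uniquely through $\iota$. We may therefore write
$$ D\iota = u\theta + \iota B, \qquad
\theta \in \ext^{1,0}_{P_*}(Y,k), \quad B \in \ext^{2,0}_{P_*}(Y,Y). $$
Since $Du=0$ and $\epsilon\iota = 0$, it follows that
\begin{equation}\label{eq:Dm}
\epsilon D^m \iota = \theta B^{m-1} \qquad (m \ge 1).
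\end{equation}
The next two lemmas contain what we need to know about $\theta$ and $B$.

\begin{lem}\label{lem:theta}
The restriction of $\theta$ to $Y_1$ is $\pm h_0$. Over the quotient Hopf
algebra $P_*' = P_*/(t_1^p, t_2^p, \ldots)$, the comodule $Y$ is trivial, and
the component of $\theta$ on $y_j$ is $\pm [t_j]$.
\end{lem}

\begin{proof}
From (\ref{eq:sigmaM}) we get the cofiber sequence
$$ \Sigma W \to k \otimes_A V \to W \xrightarrow{D} \Sigma^2 W. $$
On $H_1$ it gives the short exact sequence
$$ 0 \to k \to I_{n+1}/(I \cdot I_{n+1}) \to Y \to 0, $$
whose kernel is spanned by $v_0 = p$. Pushing the cofiber sequence out along
$\epsilon$ and pulling it back along $\iota$ does not change this short exact
sequence. Hence its extension class is $\pm\epsilon D \iota = \pm\theta$. The
lemma now follows from the formula
$\eta_R(v_j) \equiv \sum_{i=0}^j v_i t_{j-i}^{p^i} \pmod{I^2}$
\cite[\S 4.3]{Ravenel}.
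\end{proof}

\begin{lem}\label{lem:B}
For $1 \le j \le n$, the restriction of $B$ to $Y_j$ lifts uniquely to a map
$B_j: Y_j \to \Sigma^2 Y_{j-1}$. For $j \ge 2$ the following square commutes,
where the vertical maps are the projections to the top cells.
$$ \xymatrix@C+3em{
Y_j \ar[r]^{B_j} \ar[d] & \Sigma^2 Y_{j-1} \ar[d] \\
Y_j/Y_{j-1} \ar[r]_-{\pm b[j-1,j]} & \Sigma^2 Y_{j-1}/Y_{j-2}
} $$
\end{lem}

\begin{proof}
Since $H^{m,t}(P_*) = 0$ for $m>0$ and $t \le 0$, we have
\begin{equation}\label{eq:vanish}
[Y_j, \Sigma^m Y/Y_{j-1}] = 0 \qquad (m>0).
\end{equation}
This gives the first statement.

Let $j \ge 2$, and consider the comodule
$Q = J/(J^2 + (v_1,\ldots,v_{j-2}))$. It is free over $V$ on
$v_{j-1},\ldots,v_n$, so it is linear, and $Q/IQ = Y/Y_{j-2}$. The element
$v_{j-1}$ is primitive in $Q$, and we have \cite[\S 4.3]{Ravenel}
$$ \eta_R(v_j) \equiv v_j + v_{j-1}t_1^{p^{j-1}} - v_{j-1}^p t_1
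\pmod{I_{j-1}}. $$
The last term vanishes in $Q$. So there is a comodule map $N \to Q$, where
$N$ is free over $F$ on two generators mapping to $v_{j-1}$ and $v_j$, and
has extension class $\pm[t_1^{p^{j-1}}]$. Note that
$k \otimes_F N = Y_j/Y_{j-2}$.

We now have two maps
$$ Y_j \xrightarrow{\partial\iota} k \otimes_F J \to k \otimes_F Q
\qquad \text{and} \qquad
Y_j \to k \otimes_F N \to k \otimes_F Q. $$
They induce the same map to $Q/IQ$, so they are equal by
Lemma~\ref{lem:linear}. Compose each of them with $k \otimes_F \sigma_Q$,
project to $\Sigma^2 Q/IQ$, and use the naturality of $\sigma$. The first
map gives
$$ Y_j \xrightarrow{B_j} \Sigma^2 Y_{j-1} \to \Sigma^2 Y_{j-1}/Y_{j-2} \to
\Sigma^2 Y/Y_{j-2}. $$
By Lemma~\ref{lem:twocell}, the second gives
$$ Y_j \to Y_j/Y_{j-1} \xrightarrow{\pm b[j-1,j]} \Sigma^2 Y_{j-1}/Y_{j-2}
\to \Sigma^2 Y/Y_{j-2}. $$
By (\ref{eq:vanish}) with $m=1$, we may cancel the last map from both
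composites.
\end{proof}

\section{Proof that $\alpha_1 \sigma^{p-1}$ is non-zero}
\label{sec:mainthmpf}

In this section we prove the following proposition, and deduce
Theorem~\ref{mainthm} from it.

\begin{prop}\label{prop:nonzero}
Suppose that $2n<p$ and that an admissible sequence $(n_1,\ldots,n_r)$
exists. Then $h_0 \cdot \epsilon D^{p-1}$ is non-zero in
$\ext^{2p-1,q}_{P_*}(W,k)$.
\end{prop}

Fix such a sequence. Write $\theta_j$ for the restriction of $\theta$ to
$Y_j$, and $\times$ for the external product in $\ext_{P_*}$. The top cell of
a tensor product of comodules $Y_j$ is the tensor product of their top cells.

\begin{lem}\label{lem:wedge}
Let $j_1,\ldots,j_r \in \{1,\ldots,n\}$ have sum $2+3+\cdots+(r+1)$. The
class
$$ h_0 \cdot (\theta_{j_1} \times \cdots \times \theta_{j_r}) \in
\ext_{P_*}^{r+1,q}(Y_{j_1} \otimes \cdots \otimes Y_{j_r}, k) $$
is zero unless $j_i = w(i)+1$ for a permutation $w$ of $\{1,\ldots,r\}$. In
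that case it is the pullback of $\sgn(w)\, c\, g$ from the top cell, where
$c \in \FF_p^\times$ does not depend on $w$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:theta}, the class is a fixed sign times the restriction of
$\theta^{\times(r+1)}$ to $Y_1 \otimes Y_{j_1} \otimes \cdots \otimes
Y_{j_r}$. Since $\theta$ has odd degree, the symmetric group acts on
$\theta^{\times(r+1)}$ through the sign character. Since $r+1<p$, it follows
that $\theta^{\times(r+1)}$ is pulled back from a class $\Theta$ on
$\Lambda^{r+1}Y$.

Consider the map
$$ Y_1 \otimes Y_{j_1} \otimes \cdots \otimes Y_{j_r} \to \Lambda^{r+1}Y. $$
A basis tensor with non-zero image has distinct indices, whose sum is then at
least $1+2+\cdots+(r+1)$. So the map is zero unless $(1,j_1,\ldots,j_r)$ is a
permutation of $(1,\ldots,r+1)$. In that case it is $\sgn(w)$ times the
projection to the top cell, followed by the inclusion of the one-dimensional
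subcomodule $\Lambda^{r+1}Y_{r+1}$.

By Proposition~\ref{prop:May}(1), the restriction of $\Theta$ to
$\Lambda^{r+1}Y_{r+1}$ is a multiple of $g$. By Lemma~\ref{lem:theta}, its
image in $H^*(P_*')$ is $\pm[t_1][t_2]\cdots[t_{r+1}]$. This is non-zero,
because $P_*'$ is the tensor product of the primitively generated Hopf
algebras $\FF_p[t_i]/(t_i^p)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonzero}]
Let $Z = Y_{n_1} \otimes \cdots \otimes Y_{n_r}$, and let $f$ be the
composite
$$ f: \Sigma^r Z \to (\Sigma Y)^{\otimes r}
\xrightarrow{\iota^{\otimes r}} W^{\otimes r} \xrightarrow{\mu} W. $$
We will show that $h_0 \cdot \epsilon D^{p-1} f$ is non-zero.

By the product rule (\ref{lem:product}), $D$ is a derivation of even degree.
The map $\epsilon$ is multiplicative, and $\epsilon\iota = 0$. Using
(\ref{eq:Dm}), we find that on $Z$
\begin{equation}\label{eq:sum}
h_0 \cdot \epsilon D^{p-1} f = \pm
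\sum_{\substack{m_1+\cdots+m_r = p-1 \\ m_i \ge 1}}
\frac{(p-1)!}{m_1! \cdots m_r!} \
h_0 \cdot (\theta B^{m_1-1} \times \cdots \times \theta B^{m_r-1}).
\end{equation}
Fix a term of this sum, and put $j_i = n_i - m_i + 1$. Admissibility gives
$$ \sum j_i = 2+3+\cdots+(r+1). $$
By Lemma~\ref{lem:B}, the restriction of $\theta B^{m_i-1}$ to $Y_{n_i}$ is
zero if $j_i \le 0$, and otherwise it is
$\theta_{j_i} B_{j_i+1} \cdots B_{n_i}$. By Lemma~\ref{lem:wedge}, the term
vanishes unless $j_i = w(i)+1$ for a permutation $w$, that is, unless
$$ m_i = n_i - w(i). $$
Since $n_i>r$, these numbers are positive for every $w$. Thus each
permutation contributes exactly one term to (\ref{eq:sum}).

By Lemmas~\ref{lem:B} and \ref{lem:wedge}, the term belonging to $w$ is its
multinomial coefficient times the pullback from the top cell of $Z$ of
$$ \sgn(w)\, c\, g \cdot \prod_{i=1}^r \ \prod_{j=w(i)+1}^{n_i-1}
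\bigl(\pm b[j,j+1]\bigr). $$
The sign attached to $b[j,j+1]$ depends only on $j$. The exponent of this
factor is
$$ \#\{i : w(i)+1 \le j\} - \#\{i : n_i \le j\}, $$
which does not depend on $w$. It follows that $h_0 \cdot \epsilon D^{p-1} f$
is a unit times the pullback of $\Delta \cdot z$ from the top cell, where $z$
is the class of Proposition~\ref{prop:May}(2) and
$$ \Delta = \sum_w \sgn(w) \frac{(p-1)!}{\prod_i (n_i - w(i))!}
= (p-1)! \, \det\left( \frac{1}{(n_i-j)!} \right)_{1 \le i,j \le r}. $$
Now $(n_i-1)!/(n_i-j)!$ is a monic polynomial of degree $j-1$ in $n_i$. So
the Vandermonde determinant gives
$$ \Delta = \frac{(p-1)! \, \prod_{i<j}(n_j-n_i)}{\prod_i (n_i-1)!}. $$
This is the classical formula for the number of standard Young tableaux with
rows of lengths $n_i-i$. The numerator and denominator are products of
positive integers less than $p$, so $\Delta$ is prime to $p$.

It remains to show that the pullback of $z$ is non-zero. Let $Z'$ be the
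kernel of the projection of $Z$ to its top cell. There is an exact sequence
$$ \ext_{P_*}^{2p-r-2,q}(Z',k) \to \ext_{P_*}^{2p-r-1,q}(Z/Z',k) \to
\ext_{P_*}^{2p-r-1,q}(Z,k). $$
The composition factors of $Z'$ are copies of $k$ in degrees
$\sum \abs{v_{a_i}}$, where $1 \le a_i \le n_i$ and $\sum a_i < \sum n_i$.
So the first group vanishes by Proposition~\ref{prop:May}(3). By
Proposition~\ref{prop:May}(2), $z$ is a non-zero element of the second group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
It suffices to prove the statement about $\mathfrak{a}$, and we may assume
that $n$ is the least integer with $n \ge 2\sqrt{p-1}$. Since $p \ge 17$, the
integer $(p-1)/2$ is at least $2\sqrt{p-1}$. Therefore $2n<p$.

Let $r = \lfloor \sqrt{p-1} \rfloor$, so that $r^2 \le p-1 \le r^2+2r$. Then
$$ n = \begin{cases}
2r, & p-1 = r^2, \\
2r+1, & r^2 < p-1 \le r^2+r, \\
2r+2, & r^2+r < p-1 \le r^2+2r.
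\end{cases} $$
In each case $r^2 \le p-1 \le r(n-r)$. So $p-1$ is a sum of integers
$l_1 \le \cdots \le l_r$ lying between $r$ and $n-r$, and the sequence
$n_i = l_i+i$ is admissible.

Let $\pi: V \to k$ be the quotient map. Under extension of scalars along
$F \to k$, the class $\pi \circ \alpha_1\sigma_V^{p-1}$ is adjoint to
$h_0 \cdot \epsilon D^{p-1}$. It is non-zero by
Proposition~\ref{prop:nonzero}. The map $\pi$ factors through
$M = BP_*/\mathfrak{a}$, so the naturality of $\sigma$ shows that
$\alpha_1 \sigma_M^{p-1} \ne 0$. By Theorem~\ref{thm:obstruction}, $M$ is not
the $BP$-homology of a spectrum.
\end{proof}

\begin{rmk}
The same obstruction accounts for the absence of a $v_2^1$-self-map of $V(1)$
at the prime $3$. Take $p=3$ and $n=2$. Although $2n>p$, the conclusion of
Lemma~\ref{lem:linear} still holds for $M=J$, because $\Lambda^2 Y$ lies in a
degree greater than $\abs{v_2}$. So $\iota$ and $\theta$ are defined, and
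Lemma~\ref{lem:theta} holds. The product rule gives
$\epsilon D^2 \mu (\iota \otimes \iota) = \pm 2\,\theta \times \theta$. On
the summand $\Lambda^2 Y$ of $Y \otimes Y$ this is non-zero, as one sees over
$P_*'$, so it is a generator $\pm g_0$ of $H^{2,20}(P_*)$. At the prime $3$
there is the relation $h_0g_0 = h_1b_0 \ne 0$ \cite[\S 3]{BP}. Hence
$\alpha_1\sigma^2 \ne 0$ on $BP_*/I_3$, and we recover Toda's theorem that
$V(2)$ does not exist at $p=3$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Adams}
J.F.~Adams, On the groups $J(X)$. IV, Topology 5 (1966), 21--71.

\bibitem{AngeltveitTHH}
V.~Angeltveit, Topological Hochschild homology and cohomology of $A_\infty$
ring spectra, Geom. Topol. 12 (2008), 987--1032.

\bibitem{Angeltveit4}
V.~Angeltveit, The Smith-Toda complex $V(4)$ exists for $p \ge 11$,
arXiv:2610.23215 (2026).

\bibitem{BP}
M.~Behrens, S.~Pemmaraju, On the existence of the self map $v_2^9$ on the
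Smith-Toda complex $V(1)$ at the prime $3$, Contemp. Math. 346 (2004), 9--49;
arXiv:math/0303223.

\bibitem{Bokstedt}
M.~B\"okstedt, The topological Hochschild homology of $\ZZ$ and $\ZZ/p$,
preprint, Bielefeld (1985). For a published proof see A.J.~Blumberg,
R.L.~Cohen, C.~Schlichtkrull, Topological Hochschild homology of Thom spectra
and the free loop space, Geom. Topol. 14 (2010), 1165--1242.

\bibitem{BHS}
R.~Burklund, J.~Hahn, A.~Senger, On the boundaries of highly connected,
almost closed manifolds, Acta Math. 231 (2023), 205--344.

\bibitem{DuggerShipley}
D.~Dugger, B.~Shipley, Topological equivalences for differential graded
algebras, Adv. Math. 212 (2007), 37--61.

\bibitem{Eisenbud}
D.~Eisenbud, Homological algebra on a complete intersection, with an
application to group representations, Trans. Amer. Math. Soc. 260 (1980),
35--64.

\bibitem{HopkinsSmith}
M.J.~Hopkins, J.H.~Smith, Nilpotence and stable homotopy theory II, Ann. of
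Math. (2) 148 (1998), 1--49.

\bibitem{Hovey}
M.~Hovey, Homotopy theory of comodules over a Hopf algebroid, Contemp. Math.
346 (2004), 261--304.

\bibitem{HA}
J.~Lurie, Higher Algebra, version of September 2017.

\bibitem{Nave}
L.S.~Nave, The Smith-Toda complex $V((p+1)/2)$ does not exist, Ann. of Math.
(2) 171 (2010), 491--509.

\bibitem{OpenAI4}
OpenAI, A finite Smith--Toda complex $V(4)$ at the prime $1009$, preprint,
github.com/openai/math (2026).

\bibitem{OpenAIn}
OpenAI, Finite Smith--Toda complexes at varying primes, preprint,
github.com/openai/math (2026).

\bibitem{Pstragowski}
P.~Pstr\k{a}gowski, Synthetic spectra and the cellular motivic category,
Invent. Math. 232 (2023), 553--681.

\bibitem{PV}
P.~Pstr\k{a}gowski, P.~VanKoughnett, Abstract Goerss-Hopkins theory, Adv.
Math. 395 (2022), 108098.

\bibitem{Ravenel}
D.C.~Ravenel, Complex Cobordism and Stable Homotopy Groups of Spheres, second
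edition, AMS Chelsea Publishing, Providence, 2004.

\bibitem{Smith}
L.~Smith, On realizing complex bordism modules. Applications to the stable
homotopy of spheres, Amer. J. Math. 92 (1970), 793--856.

\bibitem{Toda}
H.~Toda, On spectra realizing exterior parts of the Steenrod algebra,
Topology 10 (1971), 53--65.

\end{thebibliography}

\end{document}
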